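\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,hmargin=30mm,vmargin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\cH}{\overline{\mathbb H}{}^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mod}{\operatorname{Mod}}

\title[Orbit closures and invariant measures]{Orbit closures and invariant measures of the mapping class group on $\mathrm{PSL}_2(\mathbb R)$ character varieties of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mapping class group, character variety, orbit closure, invariant measure, branched hyperbolic structure}

\begin{document}
\begin{abstract}
We classify the orbit closures and the invariant Radon measures of the
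mapping class group on asymptotically all components of the
$\mathrm{PSL}_2(\mathbb R)$ character variety of a closed surface.
Fix $\varepsilon>0$, let the genus $g$ be large, and let the Euler
number satisfy $0<|e|\le(2-\varepsilon)g$. Then every representation
with non-discrete image has a dense orbit in its component. Up to scale,
the ergodic invariant Radon measures are Goldman measure and the
counting measures on orbits of representations with discrete image.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$, with fundamental
group $\Gamma$, and let $G=\mathrm{PSL}_2(\mathbb R)$. For
$0<|e|\le2g-2$, the conjugacy classes of representations
$\rho:\Gamma\to G$ with Euler number $e$ form a connected symplectic
manifold $\mathcal X_e$ \cite{Goldman84,Goldman88}. The mapping class
group $\Mod(S)$ acts on it and preserves the symplectic volume $\mu_e$,
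called Goldman measure. For $|e|=2g-2$ this is the proper action on
Teichm\"uller space. Goldman conjectured that the action on every other
component is ergodic \cite[Conjecture~3.1]{Goldman06}.

March\'e and Wolff treated genus two \cite{MW16,MW19}. They also tied the
conjecture to Bowditch's question, whether every non-Fuchsian
representation has a simple closed curve with non-hyperbolic image
\cite{Bowditch}. For $g\ge3$, Lin proved ergodicity for Euler number
zero \cite{Lin}, after a local result of Bobb, Farre and Smillie
\cite{BFS}. Wan then proved it for $0<|e|\le g-1$ \cite{Wan}. In that
range Wan also showed that, for any invariant Radon measure, almost
every representation has simple curves of arbitrarily small translation
length.

These results do not describe the orbit of a given representation, and
they leave room for singular invariant measures. One obstruction is
known. If $\rho$ has discrete image, then its orbit is \emph{locally
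finite}: it has finite intersection with each compact subset of
$\mathcal X_e$ \cite[Lemma~7.3]{Wan}. We prove that in large genus, on
all but a vanishing proportion of the components, there is no other
obstruction.

\begin{theorem}\label{thm:orbits}
For every $\varepsilon>0$ there is $g_0$ such that the following holds
whenever $g\ge g_0$ and $0<|e|\le(2-\varepsilon)g$. If
$[\rho]\in\mathcal X_e$ and $\rho(\Gamma)$ is not discrete, then the
$\Mod(S)$-orbit of $[\rho]$ is dense in $\mathcal X_e$. Thus every
orbit is dense or locally finite.
\end{theorem}

There is no genericity assumption. The representation may have a kernel,
its image may have torsion, and its traces may be algebraic.

\subsection{Invariant measures and other consequences}

\begin{theorem}\label{thm:measures}
Let $g$ and $e$ be as in Theorem~\ref{thm:orbits}. Up to a scalar, the
ergodic $\Mod(S)$-invariant Radon measures on $\mathcal X_e$ are
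exactly $\mu_e$ and the counting measures on the orbits of
representations with discrete image.
\end{theorem}

In particular Goldman's conjecture holds in this range, which for large
$g$ contains the range of \cite{Wan} and is nearly twice as long.
Goldman also conjectured that every representation with dense image and
nonzero Euler number is the holonomy of a branched hyperbolic structure
\cite[Conjecture~3.9]{Goldman06}. Deroin and Tholozan proved this for
$|e|=2g-3$ and suggested orbit closures as a route to the general case
\cite{DT}. Lin proved it almost everywhere \cite{Lin}. Faraco settled
the discrete case and asked when a non-discrete orbit accumulates on a
discrete representation \cite{Faraco}.

\begin{corollary}\label{cor:main}
Let $g$ and $e$ be as in Theorem~\ref{thm:orbits}, and let
$[\rho]\in\mathcal X_e$. If $\rho$ has dense image, then it is the
holonomy of a branched hyperbolic structure, it sends a nonseparating
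simple curve to an elliptic element of infinite order, and its orbit
accumulates on every discrete representation in $\mathcal X_e$. If
$\rho$ has discrete image, then it kills an essential simple curve.
\end{corollary}

Our method does not reach small genus, Euler number zero, or the
components with $2g-2-|e|=o(g)$. We do not compute $g_0$.

Classifications of this kind were known in compact and solvable
settings. See Previte and Xia for $\mathrm{SU}(2)$ \cite{PX}, Bouilly,
Faraco and Maret for the compact components of punctured spheres
\cite{BFM,BM}, Kapovich for periods of abelian differentials
\cite{Kapovich}, and Ghazouani for affine representations
\cite{Ghazouani}.

\subsection{Branch points and the range of Euler numbers}

Call a simple curve \emph{irrational} if its image is elliptic of
infinite order. One irrational curve is enough to start the twist flow
argument of Goldman--Xia and March\'e--Wolff \cite{GX,MW16}
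(Section~\ref{sec:twist}). The difficulty is to exclude non-discrete
representations all of whose elliptic simple curves have finite order.
An answer to Bowditch's question would not exclude them.

We first prove a Margulis lemma for such representations: a four-holed
sphere whose traces are all close to $2$ has reducible image, unless a
boundary curve is killed (Section~\ref{sec:sphere}). This uses Laurent's
theorem on roots of unity. Relations among roots of unity play a similar
role in \cite{PX,LT}.

Put $B=2g-2-|e|$. After splitting off connected summands, we find in the
orbit closure a branched hyperbolic structure, of total branching order
$B$, and we gather its branch points in a ball of radius one
(Section~\ref{sec:geometry}). Moving branch points is a classical
surgery \cite{Tan,CDF}, which Lin also uses.

When $B\ge\varepsilon g$, the Gauss--Bonnet formula gives either many
handles near this ball or many thin tubes leaving it. Many handles with
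bounded holonomy lead, by the pigeonhole principle, to a curve killed in
the orbit closure (Section~\ref{sec:families}). Redundancy arguments of
this type go back to \cite{DunT} for finite targets; see \cite{CDM} for
compact ones. The tubes have unbounded length, so the pigeonhole
principle does not apply across them. We use the Margulis lemma to show
that many of them develop around a common axis and therefore end near a
common point (Section~\ref{sec:tubes}). The conclusion is that the
representation is a connected sum with a number of summands proportional
to $g$. One of these is redundant, and it produces an irrational curve
(Section~\ref{sec:end}).

\section{Loops, handles and connected sums}\label{sec:loops}

\subsection{Representations}

Write $\cH=\HH\cup\partial_\infty\HH$. If $e(\rho)\ne0$, then
$\rho(\Gamma)$ is either dense or a cocompact lattice \cite{FW}. In both
cases $G=C\rho(\Gamma)$ for a compact set $C$. For a lattice,
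$2\pi|e(\rho)|$ is an integer multiple of the area of the quotient. By
Selberg's lemma, the elements of finite order in $\rho(\Gamma)$ always
have bounded order. Two nontrivial elements of $G$ commute exactly when
they lie in one one-parameter subgroup.

An \emph{invariant set} is a nonempty closed subset of
$\operatorname{Hom}(\Gamma,G)$, of constant Euler number, that is
preserved by conjugation and by orientation-preserving automorphisms of
$\Gamma$. The smallest one containing $\rho$ is denoted by $Z(\rho)$.
We use these terms in every genus $g\ge1$.

\subsection{Systems of loops}

A \emph{system} is a finite set of simple loops based at a point $o$ and
disjoint elsewhere. We cut the circle of directions at $o$, so that the
ends of the loops are linearly ordered. In a list of ends, $a$ denotes
the initial end of the loop $a$, and $\bar a$ its final end. The loop is
\emph{positive} if $a$ precedes $\bar a$. Two positive loops are
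\emph{crossing}, \emph{nested} or \emph{successive} when their ends
occur in the order
\[
 a\,b\,\bar a\,\bar b,\qquad a\,b\,\bar b\,\bar a,\qquad
 a\,\bar a\,b\,\bar b,
\]
respectively. In the first two cases $a^{-1}b$ is simple. In the third
case $ab$ is simple and positive.

An end adjacent to an end of a loop $u$ can be \emph{slid} along $u$.
This gives a new system, in which one loop is multiplied by $u^{\pm1}$.
Sliding two adjacent ends of $a$ replaces $a$ by $u^{\pm1}au^{\mp1}$.

A \emph{handle} is a crossing pair $(a,b)$, or the one-holed torus that
it spans. Its boundary loop is $c=ab^{-1}a^{-1}b$, up to orientation.
Dehn twists show that $a^kb$, $ab^k$ and their conjugates by powers of
$c$ are simple and positive. Handles are \emph{successive} if their ends
fill disjoint intervals.

If $\beta_1,\beta_2,\beta_3$ are positive and cross pairwise, we can
separate their initial ends from their final ends. The resulting graph
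has two vertices, and its neighborhood is a one-holed torus with
fundamental group
\begin{equation}\label{eq:theta}
 \langle\beta_1^{-1}\beta_2,\ \beta_2^{-1}\beta_3\rangle .
\end{equation}
The next lemma is a geometric form of Culler's observation that the cube
of a commutator is a product of two commutators \cite{Culler}.

\begin{lemma}\label{lem:three}
The subsurface spanned by three successive handles $(a_i,b_i)$ contains
a handle whose fundamental group has the basis
\[
 a_3^{-1}a_2^{-1}(b_1^{-1}b_2)a_3,\qquad a_3^{-1}(b_2^{-1}b_3).
\]
\end{lemma}
\begin{proof}
Slide $\bar b_2$ along $a_3$. Then slide $\bar b_1$ along $a_2$ and
along $a_3$. The loops $b_1a_2a_3$, $b_2a_3$ and $b_3$ now cross
pairwise. Apply \eqref{eq:theta}.
\end{proof}

\begin{lemma}\label{lem:elementary}
Suppose that $\rho$ has abelian image on a handle, or that the images of
two successive handles have a common fixed point in $\cH$. Then some
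element of $Z(\rho)$ kills a nonseparating simple curve.
\end{lemma}
\begin{proof}
An abelian handle maps into a one-parameter subgroup. Dehn twists inside
the handle perform the Euclidean algorithm on the two parameters.
Either one parameter becomes zero, or both tend to zero.

In the second case we may assume that both handles act by affine maps
of $\mathbb R$ and that the later handle $(a,b)$ is not abelian.
Replacing $a$ by $ab$ if necessary, $\rho(a)$ has multiplier
$\lambda\ne1$. Let $c$ be the positive boundary loop of the earlier
handle, and put $d=ca$. Then $\rho(d)$ also has multiplier $\lambda$.
A product of powers of the twists about $d$ and $a$ conjugates $a$ and
the earlier handle by $d^n$, sends $b$ to $d^na^{-n}b$, and fixes the
other generators. These representations converge as $\lambda^n\to0$. In
the limit the earlier handle commutes with $\rho(d)$, so it is abelian.
\end{proof}

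\subsection{Connected sums}

If $\rho$ kills an essential separating curve, it induces representations
$\sigma$ and $\tau$ of two closed surfaces of positive genus. We write
$\rho=\sigma\#\tau$. Then $e(\rho)=e(\sigma)+e(\tau)$. If $\rho$ kills a
nonseparating curve $a$, it has a summand of genus one, with generators
$a,b$. We call this a \emph{compressible torus}.

Automorphisms of a summand extend to $\Gamma$. By moving the neck along
a loop, we can also conjugate $\tau$ by any element $\lambda$ of the
image of $\sigma$, without leaving the orbit. If $\tau$ is a
compressible torus, moving one side of $a$ replaces $\tau(b)$ by
$\lambda\tau(b)$.

\begin{lemma}\label{lem:replace}
Suppose that $e(\sigma)\ne0$ or $e(\tau)\ne0$. For each
$\tau'\in Z(\tau)$, the set $Z(\sigma\#\tau)$ contains the connected sum
of $\sigma$ with a conjugate of $\tau'$.
\end{lemma}
\begin{proof}
Write $\tau'=\lim h_n(\tau\circ\varphi_n)h_n^{-1}$. We have
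$h_n=k_n\lambda_n$, where $k_n$ is bounded and $\lambda_n$ is in the
image of a summand with nonzero Euler number. Conjugating the second
summand by $\lambda_n$ preserves the orbit. Pass to a subsequence on
which $k_n$ converges.
\end{proof}

\section{Irrational curves and twist flows}\label{sec:twist}

In this section $g\ge3$ and $0<|e|<2g-2$. Let $U\subset\mathcal X_e$ be
the set of classes having an irrational nonseparating curve. We give
pointwise versions of arguments from \cite[\S6]{MW16}, and we use the
following theorem.

\begin{theorem}[{\cite[Theorem~1.6]{MW16}}]\label{thm:mw}
The group $\Mod(S)$ acts ergodically, with respect to $\mu_e$, on the set
of classes that send some simple curve to a non-hyperbolic element.
\end{theorem}

Consider a handle $(a,b)$ with nonabelian image and boundary loop $c$.
If the image of $c$ is elliptic, then $a$ and $b$ have hyperbolic images
with crossing axes. If it is parabolic, then at least one of them has
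hyperbolic image. So a nonabelian handle always contains a simple loop
with hyperbolic image.

\begin{lemma}\label{lem:separating}
If $\sigma$ has an irrational simple curve, then $Z(\sigma)$ contains a
representation with an irrational nonseparating curve.
\end{lemma}
\begin{proof}
Suppose that the curve $\gamma$ cuts $S$ into $S_1$ and $S_2$, where
$S_1$ has genus at least two. Each side contains a nonabelian handle,
because $\sigma(\gamma)\ne1$. Work in the disk model with
$\sigma(\gamma)$ fixing $0$, and let $(\alpha_u,\beta_u)$ be the first
row of a lift of $\sigma(u)$ to $\mathrm{SU}(1,1)$.

By twisting about $\gamma$ and taking limits, we can conjugate
$\sigma|_{S_2}$ by any rotation about $0$. For positive simple loops
$u\subset S_1$ and $v\subset S_2$, the trace of the simple curve $uv$
then covers the interval with center
$2\operatorname{Re}(\alpha_u\alpha_v)$ and radius $2|\beta_u\beta_v|$.
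It is therefore enough to find a nonseparating $u$ and a $v$ with
\begin{equation}\label{eq:uv}
 |\operatorname{Re}(\alpha_u\alpha_v)|<|\beta_u\beta_v| .
\end{equation}
Choose the first handle $(a,b)$ of $S_1$ nonabelian, with boundary $c$.

Suppose that $\sigma(c)$ is not elliptic. The conjugates of $a$ or of
$b$ by powers of $c$ contain an unbounded sequence of constant trace.
Along it $\alpha_u/|\beta_u|\to\pm i$. Take $v$ with hyperbolic image.
Then $|\operatorname{Im}\alpha_v|<|\beta_v|$, and \eqref{eq:uv} follows.

Suppose that $\sigma(c)$ is elliptic. If $\sigma$ kills the second
handle of $S_1$, we move a generator of this compressible torus so that
its image is $\sigma(\gamma)$, and we are done. Otherwise that handle
contains a positive loop $w$ with $\sigma(w)\ne1$. Along the four
sequences $u_n=a^{\pm n}b$ and $u_n=ab^{\pm n}$, the points
$\sigma(u_n)^{-1}0$ have four distinct limits on the circle. Choose a
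sequence whose limit is not fixed by $\sigma(w)$. Since
\[
 \frac{\sigma(u)0}{\sigma(u)^{-1}0}=-\frac{\alpha_u}{\bar\alpha_u},
\]
the arguments of $\alpha_{u_n}$ and $\alpha_{u_nw}$ have different limits
modulo $\pi$. The constructions above also give an unbounded sequence
$v_n$ in $S_2$, and we may assume that $\arg\alpha_{v_n}$ converges.
Along an unbounded sequence $|\alpha|/|\beta|\to1$. So for large $n$,
one of the pairs $(u_n,v_n)$ and $(u_nw,v_n)$ satisfies \eqref{eq:uv}.
\end{proof}

\begin{lemma}\label{lem:span}
At each $[\sigma]\in U$, the differentials of the traces of the
irrational nonseparating curves span the cotangent space.
\end{lemma}
\begin{proof}
We identify loops with lifts of their images to
$\mathrm{SL}_2(\mathbb R)$. A dot denotes the derivative along a tangent
vector annihilated by all these differentials.

Let $a$ be irrational and nonseparating, and let $b$ meet it once. The
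numbers $\tr(a^kb)$ are dense in an interval containing $[-2,2]$. By
Selberg's lemma, infinitely many of the curves $a^kb$ are irrational.
The derivatives of their traces have the form $A\cos(k\theta+\phi)$ with
$\theta/\pi$ irrational, so they vanish for all $k$. Thus the trace of
every curve meeting an irrational nonseparating curve once has
derivative zero.

Since $\sigma$ is nonabelian, we can choose standard generators whose
first handle $(a,b)$ is nonabelian, with $a$ irrational. This handle is
irreducible and its character is stationary, so we may assume that
$\dot a=\dot b=0$. Its boundary $c$ has trace greater than $2$. We take
$c$ diagonal.

Let $w$ be another standard generator, and let $w'$ be the other
generator of its handle. The curve $w$ meets each curve $a^kbw'$ once,
and some of these are irrational. Hence $\tr\dot w=0$. For $p=a^kb$, the
simple curve $c^jpc^{-j}w$ meets $a$ once, so
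$\tr(c^jpc^{-j}\dot w)=0$ for all $j$. Therefore
\[
 p_{12}\dot w_{21}=p_{21}\dot w_{12}=(p_{11}-p_{22})\dot w_{11}=0 .
\]
As $a$ is elliptic, $b$ and $ab$ are neither both upper triangular nor
both lower triangular. So $\dot w$ is diagonal. Next,
$pc^{-1}=apa^{-1}$ has the same trace as $p$. If $p_{11}=p_{22}$, this
forces $\tr p=0$. Taking $p$ with nonzero trace gives $\dot w=0$.
\end{proof}

\begin{proposition}\label{prop:twist}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item If some element of $Z(\rho)$ has an irrational simple curve, then
$[\rho]\in U$ and the orbit closure of $[\rho]$ contains $U$.
\item An invariant Radon measure concentrated on $U$ is a multiple of
$\mu_e|_U$.
\end{enumerate}
\end{proposition}
\begin{proof}
On the open set where a simple curve $\gamma$ is elliptic, the
Hamiltonian flow of its rotation angle is a circle action
$\Phi^\gamma$. The Dehn twist about $\gamma$ rotates each circle by that
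angle \cite{Goldman86,GX}. Let $I_\gamma$ be the set where $\gamma$ is
irrational.

Given $x\in U$, Lemma~\ref{lem:span} provides curves
$\gamma_1,\dots,\gamma_N$, irrational at $x$, for which
\[
 \Psi(t)=\Phi^{\gamma_N}_{t_N}\circ\dots\circ\Phi^{\gamma_1}_{t_1}(x)
\]
is a local diffeomorphism at $t=0$. For almost every small $t$, the
point to which $\Phi^{\gamma_j}$ is applied lies in $I_{\gamma_j}$, for
every $j$. Indeed, the angle of $\gamma_j$ at that point is an analytic
function of $t$, and at $t=0$ it is not a rational multiple of $\pi$.
So the orbit closure of $x$ contains a neighborhood of $x$. By
Theorem~\ref{thm:mw} it contains the open set of all classes with an
elliptic simple curve.

Under the hypothesis of (i), Lemma~\ref{lem:separating} shows that the
orbit closure of $[\rho]$ contains this open set. Then $\rho$ has
infinitely many distinct elliptic traces on nonseparating curves, and
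Selberg's lemma gives $[\rho]\in U$.

For (ii), let $\nu$ be the singular part of the measure. Averaging over
powers of the twist shows that $\nu|_{I_\gamma}$ is
$\Phi^\gamma$-invariant. So if $E$ is $\nu$-null, then for $\nu$-almost
every $x\in I_\gamma$ the circle through $x$ meets $E$ in a set of length
zero. Iterate this statement over the countably many finite sequences of
curves. We find that for $\nu$-almost every $x$, the point $\Psi(t)$
lies outside $E$ for almost every small $t$. Since $\nu$ is singular, we
may take $E$ of full Goldman measure. Hence $\nu=0$. The measure
therefore has an invariant density, which is constant by
Theorem~\ref{thm:mw}.
\end{proof}

\section{Four-holed spheres with traces close to two}\label{sec:sphere}

Laurent's theorem states that the torsion points of a subvariety $W$ of
$(\mathbb C^*)^n$ lie in finitely many translates of subtori, each
contained in $W$ \cite{Laurent}.

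\begin{lemma}\label{lem:laurent}
There is $\eta_0\in(0,1)$ with the following property. Let
$(y_k)_{k\in\mathbb Z}$ be a real sequence such that, for some real $x$,
\begin{equation}\label{eq:rec}
 y_{k+3}-y_k=(x^2-1)(y_{k+2}-y_{k+1}).
\end{equation}
Suppose that six consecutive terms are strictly monotone, lie in
$(2-\eta_0,2)$, and belong to $2\cos(\pi\mathbb Q)$. Then $|x|<2$, and
some term of the sequence is negative.
\end{lemma}
\begin{proof}
The recurrence is symmetric under $k\mapsto-k$. So we may write the six
terms as $y_k=2\cos\theta_k$, with $0<\theta_0<\dots<\theta_5$ small.
Eliminating $x$ gives
\[
 (y_3-y_0)(y_3-y_2)=(y_4-y_1)(y_2-y_1).
\]
With $y_k=t_k+t_k^{-1}$, this equation defines a subvariety $W$ of
$(\mathbb C^*)^5$. If $\eta_0$ is small, the torsion point
$(e^{i\theta_k})$ lies on one of Laurent's translates that contains the
identity. That translate is a subtorus, and after decreasing $\eta_0$ it
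contains $(e^{is\theta_k})$ for all real $s$.

The equation thus holds identically for $y_k=2\cos s\theta_k$. Comparing
the highest frequencies gives $2\theta_3=\theta_2+\theta_4$. In the same
way $2\theta_4=\theta_3+\theta_5$. So $y_k=2\cos(\phi+k\theta)$ for
$2\le k\le5$, with $\theta>0$ small. Now \eqref{eq:rec} gives
$x^2=2+2\cos\theta$, and then the same formula for $y_k$ holds for all
$k$.
\end{proof}

\begin{proposition}\label{prop:sphere}
There is a universal $\eta>0$ with the following property. Let $\rho$
have no irrational simple curve. Let $a,b,c$ be successive positive
loops such that $\rho$ kills none of $a,b,c,abc$. Suppose that, for
suitable lifts of $\rho(a),\rho(b),\rho(c)$, the traces of
\[
 a,\quad b,\quad c,\quad ab,\quad bc,\quad ac,\quad abc
\]
are within $\eta$ of $2$. Then $\rho(a),\rho(b),\rho(c)$ have a common
fixed point in $\cH$.
\end{proposition}

The condition on traces holds whenever the three images are close to
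given elements of one unipotent one-parameter subgroup. These elements
may be trivial.

\begin{proof}
The loops span a four-holed sphere. Suppose that its image is
irreducible. Call an interior simple curve \emph{degenerate} if one of
the two pairs of pants that it bounds has abelian image. The boundary
traces leave at most twelve possible values for the trace of a
degenerate curve.

One of $ab$ and $bc$ is nondegenerate. Indeed, suppose first that $a$
and $b$ commute. Then $c$ commutes with neither, so $bc$ is
nondegenerate. Suppose instead that they do not commute and that $ab$
commutes with $c$. Then $b$ and $c$ do not commute. If $bc$ commuted with
$a$, the nontrivial element $abc$ would commute with $a$ and $c$, and the
image would be abelian.

Let $d$ be a nondegenerate curve, of trace $x$. Choose successive
generators with $d=ab$, and put
\[
 w_{2k}=\tr(d^kbd^{-k}c),\qquad w_{2k+1}=\tr(d^kad^{-k}c).
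\]
These are the traces of the \emph{neighbors} of $d$, the simple curves
meeting it twice. The even and the odd subsequence both satisfy
\eqref{eq:rec}. They are not both constant. Otherwise the twist about
$d$ would fix an irreducible character, so some matrix would commute
with $c$ and act on $a,b$ as conjugation by $d$. That matrix would be
$\pm d$, and $d$ would be degenerate.

The numbers $x,w_j,w_{j+1}$ satisfy Fricke's cubic equation. When $x$
and the boundary traces equal $2$, the equation reads
$(w_j+w_{j+1}-4)^2=0$. Therefore
\begin{equation}\label{eq:step}
 w_{j\pm1}=4-w_j+o(1)\qquad\text{whenever }|w_j-2|\le2 ,
\end{equation}
where the error tends to zero as $x$ and the boundary traces tend to $2$.

We claim that there is $\eta_1\in(0,\eta_0)$ such that $x<2$ whenever
$x$, the boundary traces and one $w_j$ are within $\eta_1$ of $2$.
Suppose that $x\ge2$. A nonconstant solution of \eqref{eq:rec} is then
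unbounded and has at most one turning point. By \eqref{eq:step}, one of
the two subsequences passes from near $2$ to below $2-\eta_0/2$ in steps
of size $o(1)$. Its values in $(-2,2)$ are traces of elements of finite
order. This contradicts Lemma~\ref{lem:laurent}, and the claim follows.

Now take $\eta$ much smaller than $\eta_1$, and let $d$ be a
nondegenerate curve among $ab$ and $bc$. By the claim, $x<2$. The claim
also applies to the neighbors of $d$. So the $w_j$ take at most twelve
values in $[2,2+\eta_1]$. In view of \eqref{eq:step}, no $w_j$ can leave
$(2-\eta_1,2+\eta_1)$.

A nonconstant subsequence has the form $C+A\cos(\phi+k\alpha)$, where
$\alpha>0$ tends to zero with $\eta$. At most twelve of its values are
at least $2$. It therefore has six consecutive strictly monotone terms in
$(2-\eta_0,2)$. By Lemma~\ref{lem:laurent} it has a negative term, a
contradiction.
\end{proof}

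\section{Branched structures with concentrated branch points}\label{sec:geometry}

A \emph{branched hyperbolic structure} with holonomy $\rho$ is a
$\rho$-equivariant map $f:\widetilde S\to\HH$ that is everywhere locally
equivalent to $z\mapsto z^k$ for some $k\ge1$. We allow either
orientation of $\HH$. The pulled-back metric is locally
$\mathrm{CAT}(-1)$. Its area is $2\pi|e|$, and its branching orders add
up to $B=2g-2-|e|$.

Consider the following conditions on an invariant set $Z$.
\begin{enumerate}[label=\textup{(Z\arabic*)},leftmargin=3em]
\item No element of $Z$ has an irrational simple curve.
\item No element of $Z$ kills a nonseparating simple curve.
\item No element of $Z$ has the form $\sigma\#\tau$ with
$e(\sigma)e(\tau)>0$.
\end{enumerate}
We call $Z$ \emph{reduced} if it satisfies all three and has nonzero
Euler number. This section and the next two prove the following theorem.

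\begin{theorem}\label{thm:reduced}
For every $\varepsilon>0$ there is $g_1$ such that every reduced
invariant set in genus $g\ge g_1$ satisfies $B<\varepsilon g$.
\end{theorem}

\subsection{Shortest spines}

Lin's existence theorem \cite{Lin} assumes that all simple curves have
hyperbolic image. We need a statement that allows elliptic ones.

\begin{proposition}\label{prop:spine}
An invariant set $Z$ satisfying \textup{(Z2)} contains either the
holonomy of a branched hyperbolic structure, or a connected sum of two
representations of Euler number zero.
\end{proposition}
\begin{proof}
Assume that the second alternative fails. A \emph{spine} consists of
$\sigma\in Z$, a graph $K\subset S$ whose faces are disks, and a
$\sigma$-equivariant map $f$ from the lift of $K$ to $\HH$ that is
geodesic on each edge. Its length is the sum of the lengths of the edges
of $K$. An edge of length zero is called \emph{null}.

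The length does not increase if we delete an edge between distinct
faces, delete a leaf, or straighten a bivalent vertex. These operations
lead to finitely many graphs up to homeomorphism. For each of them, a
bound on the length bounds $\sigma$ up to conjugacy. So there is a
shortest spine. We choose one with a single face $F$, in which all null
edges are loops.

\emph{Folding.} Suppose that two non-null sides of a face are separated
only by null sides, come from different half-edges, and meet at an angle
at most $\pi/2$. Slide one of them along the null sides until the two
are adjacent. Then replace short initial segments of both by a Steiner
tripod. This shortens the spine. So no shortest spine has such a corner.

\emph{Trivial necks.} We claim that no shortest spine contains a simple
cycle of null edges that is killed by $\sigma$ and has non-null edges on
both sides. By (Z2) such a cycle separates. Capping the two sides gives
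spines $K_1,K_2$ for representations $\sigma_1,\sigma_2$. Neither side
is a sphere, since a sphere could be discarded. We may assume that
$e(\sigma_1)\ne0$. By Lemma~\ref{lem:elementary}, the image of
$\sigma_2$ is unbounded.

The developed image of any spine for $\sigma_1$ meets that of $K_2$.
This is clear if $\sigma_1$ has dense image. If its image is a cocompact
lattice, the first developed graph contains closed curves that follow
arbitrarily large circles at bounded distance, while the second is
connected and unbounded.

At a common point, we can form the connected sum at any corner of each
graph. This gives a spine for a representation in the orbit of $\sigma$,
and the lengths add. Hence $K_1$ cannot be shortened. It follows that
the directions of the non-null edges of $K_1$ at the common point do not
lie in an open half-plane. Otherwise the null edges at that point would
have trivial holonomy, and we could shorten $K_1$ by moving the point.
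So some edge of $K_1$ makes an angle at most $\pi/2$ with an edge of
$K_2$. Choose the corners so that these two edges become adjacent, and
fold. This contradiction proves the claim.

\emph{The face is embedded.} The spine has positive length, by
Lemma~\ref{lem:elementary}. Suppose that two points $p,q\in\partial F$
have the same image $y$, and that both arcs between them have positive
length. Join $p$ to $q$ by a null edge across $F$, creating faces
$F_1,F_2$. Every edge between these faces is null, since it could
otherwise be deleted.

Gluing the non-null sides of $F_1$ in pairs therefore gives a surface
with boundary. Let $\gamma$ be its boundary component containing the new
edge, pushed slightly inside. We may take $f$ constant along a lift of
$\gamma$, so that $\sigma(\gamma)$ fixes $y$. By the previous step,
$\sigma(\gamma)\ne1$. Powers of the twist about $\gamma$ preserve the
length, and they rotate the image of $F_1$ relative to that of $F_2$ by
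the powers of $\sigma(\gamma)$. For some power, the two non-null sides
of $F$ next to $p$ meet at an angle at most $\pi/2$. This is impossible.
Thus $f(\partial F)$ is a Jordan polygon.

\emph{Opening the null edges.} Glue the sides of the region bounded by
this polygon. We obtain a closed hyperbolic cone surface. The surface
$S$ is recovered by removing disks around certain cone points and
inserting neighborhoods $P$ of the bouquets of null loops. The other
cone angles are multiples of $2\pi$.

The holonomy of each $P$ fixes a point $y$, so $P$ is planar by
Lemma~\ref{lem:elementary}. Let $2\pi\alpha_1,\dots,2\pi\alpha_r$ be the
adjacent cone angles. The product of the boundary rotations is trivial,
so $N=\sum\alpha_j$ is an integer. For distinct nonzero $z_j$, consider
the multivalued function
\[
 \phi(z)=z^N\prod_j(z-z_j)^{-\alpha_j}
\]
on the Riemann sphere. For large $M$, the set $\{|\phi|\le M\}$ is a copy
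of $P$. The monodromy of $\phi$ is the holonomy of $P$, and on the $j$th
boundary circle $\phi$ turns monotonically through $2\pi\alpha_j$. Scale
$\phi$ into a small disk centered at $y$, and glue it in place of the
disks around the cone points. The result is a branched structure with
holonomy $\sigma$.
\end{proof}

\begin{corollary}\label{cor:nozero}
No element of a reduced set has a summand of Euler number zero.
\end{corollary}
\begin{proof}
Take such a summand $\tau$ of least genus. By Lemma~\ref{lem:replace},
$Z(\tau)$ satisfies (Z2). A branched structure has nonzero Euler number,
so Proposition~\ref{prop:spine} splits an element of $Z(\tau)$ into two
summands of Euler number zero. By Lemma~\ref{lem:replace}, this
contradicts minimality.
\end{proof}

\subsection{Moving the branch points}

Let $Z$ be reduced, with $B\ge1$, and fix the holonomy $\rho\in Z$ of a
branched structure. Let $m$ bound the orders of the torsion elements of
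$\rho(\Gamma)$.

We use a Delaunay triangulation whose vertices are the branch points;
compare \cite[\S4]{MS}. It has at most $6g+3B$ edges, each of length at
most twice the diameter. Two vertices at distance at most $s$ in
$\widetilde S$ are joined by a chain of edges of length at most $s$.
Indeed, either they span an edge, or some third vertex is closer to both
than they are to each other. For a vertex $p\in\widetilde S$, let $C_s$
be the set of vertices joined to $p$ by such chains.

\begin{lemma}\label{lem:cluster}
For each $D$ there is $s_0>0$ such that, in every structure with
holonomy $\rho$ and diameter at most $D$, the stabilizer of $C_s$ has
finite cyclic image under $\rho$ for all $p$ and all $s\le s_0$.
\end{lemma}
\begin{proof}
Contract a maximal tree in the graph of edges of length at most $s$
containing the image of $p$. The remaining edges form a system
generating the stabilizer. For any two of its loops $a,b$, one of $ab$
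and $a^{-1}b$ is simple. All these simple loops consist of boundedly
many short edges.

We claim that for small $s$, each of them that is essential has elliptic
image. If not, take counterexamples with $s\to0$. After remarking and
passing to a subsequence, the triangulation and the loop are fixed and
the developed triangles converge. The limit representation lies in $Z$.
It sends the loop to a limit of non-elliptic elements that fixes a point
of $\HH$, hence to the identity. By (Z2) the loop separates. Each side is
a union of limit triangles, all weakly of the same orientation. So the
two Euler numbers do not have opposite signs. This contradicts (Z3) or
Corollary~\ref{cor:nozero}.

By (Z1), these elliptic images have order at most $m$. So their fixed
points lie within $O(s)$ of $f(p)$. The angles of two rotations and of
their product determine finitely many possible distances between the two
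centers. For small $s$, all the centers therefore coincide.
\end{proof}

\begin{proposition}\label{prop:gather}
There is a branched structure with holonomy $\rho$ in which all branch
points lie within distance $1$ of one point $o$.
\end{proposition}
\begin{proof}
Let $K$ be a connected graph containing some of the branch points.
Initially $K$ is a single branch point $o$. Let $d$ be the distance from
$K$ to the remaining branch points. We change the structure away from
$K$ until $d\le1/B$, and then add a shortest connecting arc to $K$.
Repeating this fewer than $B$ times proves the proposition.

Suppose that $d>1/B$, and let $p$ be a lift of a branch point realizing
$d$. Assume that the diameter is at most a constant $D$, to be fixed
below. Take $s_0<1/B$ as in Lemma~\ref{lem:cluster}, and put $M=100mB$.
The set $C_s$ changes only when $s$ passes the length of an edge. So
$C_s=C_{Ms}$ for some $s=s_0M^{-j}$ with $1\le j\le6g+3B+1$.

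Let $\Lambda$ be the image of the stabilizer of $C_s$. The set $f(C_s)$
has at most $mB$ points, so its diameter is at most $mBs$. Let $y$ be
the fixed point of $\Lambda$. If $\Lambda$ is trivial, let $y$ be any
point at distance $s$ from $f(p)$. Let $\Delta$ be the disk of radius
$r=20mBs$ about $y$, and let $W$ be the component of $f^{-1}(\Delta)$
containing $p$. The set $f(C_s)$ lies within $r/10$ of $y$.

A shortest path in $\overline W$ bends only at branch points, and its
segments have length at most $2r$. Since $Ms=5r$, the branch points in
$\overline W$ are exactly those of $C_s$, and $\overline W$ lies within
$2r$ of $C_s$. So any translate of $\overline W$ that meets
$\overline W$ comes from the stabilizer of $C_s$. Also, $\overline W$
misses the lifts of $K$. We may therefore replace $f$ on $W$ by
$h\circ f$ and extend equivariantly, for any homeomorphism of $\Delta$
of the form
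\[
 h(t,\vartheta)=(R(t),\vartheta+\psi(t))
\]
in polar coordinates that is the identity on $\partial\Delta$. This
preserves the holonomy.

Let $w\in\partial W$ be a lift of the last point at which a shortest path
from $p$ to $K$ meets the image of $\overline W$. The rest of the path has
length at most $d-0.9r$. Take the maximal region of $W$ adjacent to $w$
that covers an annulus $r_1<t<r$ without branching. We have $r_1>0$.
Otherwise $C_s$ would be a single point over $y$ with trivial stabilizer,
contrary to the choice of $y$. The inner boundary of this region contains
a branch point. Choose $R(r_1)=0.9r$, and choose the real number
$\psi(r_1)$ so that this branch point moves onto the radius through $w$.
Then $d$ decreases by at least $0.8r$.

The image of $\overline W$ in the new surface has diameter at most
$(2B+4)r$. So the diameter of the surface grows by at most a constant,
depending only on $B$, times the decrease of $d$. We can thus fix $D$ in
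advance for the whole process. Then $r$ is bounded below, and $d\le1/B$
after finitely many steps.
\end{proof}

\section{Large families of loops}\label{sec:families}

Suppose that Theorem~\ref{thm:reduced} fails for some $\varepsilon$.
Then there are reduced sets $Z_n$ in genus $g_n\to\infty$ with
$B_n\ge\varepsilon g_n$. Choose $\rho_n\in Z_n$ as in
Proposition~\ref{prop:gather}. We keep this sequence throughout
Sections~\ref{sec:families} and~\ref{sec:tubes}, and omit the index $n$.

A family of objects is \emph{large} if its cardinality tends to infinity
with $n$. Bounds and limits are understood to be uniform over the family.
We freely conjugate $\rho$ and pass to subsequences and large
subfamilies. Thus we may assume that a large bounded family in $G$
converges to a single element, and that a large family of positive
numbers is bounded or tends to infinity. By Ramsey's theorem, we may
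assume that the loops of a large system are pairwise crossing, pairwise
nested or pairwise successive.

\subsection{Commuting loops}

\begin{lemma}\label{lem:commute}
Let $(c_i)$ be a large family of successive loops whose images are
nontrivial and converge to a parabolic element or to the identity. Then
the images of a large subfamily commute.
\end{lemma}
\begin{proof}
Otherwise we may assume that no two images commute. We orient the loops
positively. Proposition~\ref{prop:sphere} applies to $c_1,c_2,c_i$ for
all $i>2$ but at most one. So we may assume that all the images fix
$\infty$ in the upper half-plane model. At most one of them is parabolic.
We may thus assume that they are dilations, with multipliers on the same
side of $1$ and tending to $1$.

Take five consecutive disjoint pairs of these loops. For a pair $c,c'$
with product $d$, the finite fixed point of $\rho(d)$ lies strictly
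between those of $\rho(c)$ and $\rho(c')$. Twisting about $d$ conjugates
the pair by powers of $\rho(d)$. The two axes then sweep across the two
sides of the axis of $\rho(d)$, in steps tending to zero. Hence, given
any point of $\HH$, the pair provides several simple loops, with distinct
axes, whose axes pass within distance $1$ of that point. Seen from that
point, their images tend to the identity.

Extend the ten loops to a system generating $\Gamma$. It contains a loop
$u$ whose image does not fix $\infty$. At least three of the five pairs
fill intervals that contain no end of $u$. From three such pairs choose
loops $a,b,c$ as above, with $a$ adjacent to an end of $u$. Slide $a$
along $u$. After orienting $u$ suitably, this replaces $a$ by $uau^{-1}$.

Fix $y\in\HH$. Choose $b$ and $c$ with distinct axes passing near $y$.
Choose $a$ with axis passing near $\rho(u)^{-1}y$ and not ending at
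$\rho(u)^{-1}\infty$. The loops $uau^{-1},b,c$ are successive, and seen
from $y$ their images tend to the identity. The last two have $\infty$ as
their only common fixed point, and the first does not fix $\infty$. In
particular their product, in any order, is not killed. This contradicts
Proposition~\ref{prop:sphere}.
\end{proof}

\subsection{Bridges}

A family of \emph{bridges} is a system made of triples $(c_i,b_i,c_i')$
with the following property. The initial end of $b_i$ is the only end
between the two ends of $c_i$, and the final end of $b_i$ is the only end
between the two ends of $c_i'$. Thus $b_i$ leaves through the curve $c_i$
and returns through the curve $c_i'$. The bridge is \emph{simple} if
$c_i'=b_i^{-1}c_i^{\pm1}b_i$. Successive handles $(a_i,b_i)$ give simple
bridges with $c_i=a_i$.

\begin{lemma}\label{lem:bridges}
A large family of bridges gives a large family of successive handles,
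generated by words of bounded length in the elements $c_i$, $c_i'$ and
$b_i^{-1}b_j$.
\end{lemma}
\begin{proof}
After reversing the order of the ends if necessary, we may assume that
all $b_i$ are positive. If they cross pairwise, apply \eqref{eq:theta} to
consecutive triples. If they are nested, use the handles spanned by
$c_{2i}'$ and $b_{2i-1}^{-1}b_{2i}$. If they are successive, apply
Lemma~\ref{lem:three} to consecutive triples of the handles $(c_i,b_i)$.
\end{proof}

\begin{lemma}\label{lem:simple}
There is no large family of simple bridges for which $\rho(c_i)$ and
$\rho(c_i')$ converge to two elements, possibly trivial, of one unipotent
one-parameter subgroup.
\end{lemma}
\begin{proof}
The curves $c_i$ are nonseparating, so their images are nontrivial by
(Z2). By Lemma~\ref{lem:commute}, we may assume that the $\rho(c_i)$ lie
in a one-parameter subgroup $T$, and the $\rho(c_i')$ in a one-parameter
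subgroup $T'$. These subgroups have a common fixed point $\xi\in\cH$.
This is clear if $T=T'$. Otherwise it follows from
Proposition~\ref{prop:sphere} applied to $c_1,c_2,c_3'$.

Each $\rho(b_i)$ conjugates $T'$ to $T$, so it sends $\xi$ to one of the
at most two fixed points of $T$. We may assume that this point is
independent of $i$. Then all the handles of Lemma~\ref{lem:bridges} fix
$\xi$. By Lemma~\ref{lem:elementary}, this contradicts (Z2).
\end{proof}

\subsection{Systems with bounded holonomy}

The \emph{genus} of a system is the genus of its regular neighborhood.

\begin{proposition}\label{prop:bounded}
There is no system whose genus tends to infinity and whose loops have
bounded images.
\end{proposition}
\begin{proof}
We show that for each fixed $N$ there are $N$ successive handles
$(a_i,b_i)$ with $\rho(a_i)\to1$ and $\rho(b_i)$ bounded. Then also
$\rho(b_i^{-1}a_ib_i)\to1$. Letting $N$ grow slowly contradicts
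Lemma~\ref{lem:simple}.

Call curves in the neighborhood of the system \emph{independent} if their
homology classes are linearly independent modulo the radical of the
intersection form. The system contains a large independent family of
positive loops $u_i$. We may assume that their images converge to one
element.

Suppose that the $u_i$ are crossing or nested. The curves
$u_{2i-1}^{-1}u_{2i}$ for $1\le i\le N$ are simple, disjoint and
independent, and their images tend to $1$. They are still independent in
a subsystem obtained by adding at most $N$ loops to
$u_1,\dots,u_{2N}$. In the neighborhood of this subsystem, complete them
to $N$ successive handles. There are finitely many combinatorial
possibilities. So the new generators, and the paths used to base the
curves, are words of bounded length. These are the required handles.

Suppose that the $u_i$ are successive. For each $i$ choose a positive
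loop $v_i$ of the system that crosses $u_i$. It crosses at most two of
the $u_j$, so we may assume that it crosses only $u_i$. Then the $v_i$
are independent, and we may assume that their images converge. If they
are crossing or nested, the previous case applies. If they are
successive, we may assume that the handles spanned by $u_i$ and $v_i$
are successive, with their ends in the same pattern. For each consecutive
triple, the two generators in Lemma~\ref{lem:three} have images with the
same limit. Their quotient is a primitive element of that handle whose
image tends to $1$. A change of basis gives the required handles.
\end{proof}

\section{Crossing the thin tubes}\label{sec:tubes}

Let $\Sigma$ be the surface given by Proposition~\ref{prop:gather}. Its
area is at most $4\pi g$.

At a point at distance at least $1$ from the branch points, the unit ball
in the universal cover is a hyperbolic disk. The proof of the Margulis
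lemma takes place inside this disk. So there is a universal $\delta>0$
such that the loops of length at most $3\delta$ at such a point generate
a cyclic group.

A \emph{tube} is a maximal annulus without branch points that is foliated
by parallel closed curves of constant curvature and of length less than
$\delta$. Its leaves develop into orbits of a one-parameter subgroup. We
consider tubes only outside the ball of radius $3$ about $o$. There
they are disjoint, and every point outside them has injectivity radius at
least $\delta/4$. Distinct tubes are not homotopic, since by Gauss--Bonnet
an annulus between two leaves has no branch point. So there are at most
$3g$ tubes.

\subsection{The ball around the branch points}

For almost every $L>4$, the ball of radius $L$ about $o$ is bounded by
circular arcs of radius at least $L-1$, meeting at concave corners. Let
$H$ be the union of this ball with its complementary disks. The
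Gauss--Bonnet formula gives
\begin{equation}\label{eq:gb}
 2\pi\chi(H)\le-2\pi B+2\operatorname{length}(\partial H).
\end{equation}
Given constants $\kappa>0$ and $L_0>4$, the coarea formula provides
$L\in[L_0,L_0+4\pi/\kappa]$ with
$\operatorname{length}(\partial H)\le\kappa g$. We use such an $L$.

The group $\pi_1(H)$ is generated by a system of loops of length at most
$2L$, dual to edges of the cut locus of $o$. By
Proposition~\ref{prop:bounded}, the genus of $H$ is bounded. Call a
component of $\partial H$ \emph{short} if its length is at most
$\delta/10$. A short component lies in a tube and is homotopic to its
leaves. At most $10\kappa g/\delta$ components are not short. So for small
$\kappa$, inequality \eqref{eq:gb} shows that there are at least
$\varepsilon g/2$ short components.

\begin{lemma}\label{lem:arcs}
There are constants $R_1$ and $\kappa$, depending only on $\varepsilon$,
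such that for every large $L_0$ there is a large family of pairwise
disjoint arcs $\alpha_i$ outside $H$ with the following properties. Each
starts on a short component of $\partial H$, runs through $k\le R_1$
distinct tubes, and has length at most $R_1$ outside the tubes. Different
arcs use different tubes. All the arcs end in the same one of three ways:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item on another short component of $\partial H$;
\item on the arc itself, outside the tubes, closing a cycle that runs
through a tube;
\item at the base point of a handle outside the tubes, whose two loops
have length at most $R_1$. These handles are disjoint from each other and
from the other arcs.
\end{enumerate}
\end{lemma}
\begin{proof}
The \emph{reduced length} of a path outside $H$ is its length outside the
tubes plus the number of tubes it meets. By packing, the number of tubes
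and the area within reduced distance $R$ of a point are bounded in terms
of $R$.

Consider the short components at reduced distance more than $3R$ from
every other component of $\partial H$. Their reduced
$(R+1)$-neighborhoods are disjoint. Suppose that the reduced
$R$-neighborhood of one of them is not a whole component of
$\Sigma\setminus H$. Then the $(R+1)$-neighborhood contains at least $cR$
disjoint tubes or disks of radius $\delta/4$, with $c>0$ universal. If $R$
is large in terms of $\varepsilon$, this happens for at most
$\varepsilon g/8$ components. Now take $\kappa$ so small that at most
$\varepsilon g/8$ short components lie within reduced distance $4R$ of a
component that is not short.

At least $\varepsilon g/4$ short components remain. Each is joined to
another short component by an arc of reduced length at most $3R$, or is
the whole boundary of a subsurface of reduced radius at most $R$. In the
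first case each arc meets, or shares a tube with, boundedly many others.
A subfamily then satisfies (a).

In the second case the subsurfaces are disjoint and have positive genus.
Each consists of boundedly many tubes and boundedly many thick pieces of
bounded diameter. Either the tubes form a cycle or some thick piece has
positive genus. This gives (b) or (c).
\end{proof}

We fix $L_0$ large in terms of $R_1$ and $\delta$, and we may assume that
$k$ does not depend on $i$. Extend $\alpha_i$ backwards to $o$ by a
shortest path. In case (a), extend its other end to $o$ as well. These
paths do not cross, so we can make them disjoint away from $o$.

Lift $\alpha_i$ from a fixed lift of $o$, and develop it. Let $p_i^j$ and
$q_i^j$ be the developed points at which the original arc begins and ends
its passage through its $j$th tube. Let $c_i^j$ be the loop that follows
$\alpha_i$ into that tube, goes once around it, and returns. For fixed $j$
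these loops are successive. Their images are nontrivial, and
$\rho(c_i^j)$ moves $p_i^j$ and $q_i^j$ by at most $\delta$.

For each $j$, we may assume that the width of the part of the tube crossed
by $\alpha_i$ is bounded or tends to infinity. In the second case we say
that $j$ is \emph{long}. The translation length or rotation angle of
$\rho(c_i^j)$ then tends to zero.

\subsection{Tubes with a common axis}

\begin{lemma}\label{lem:widths}
Suppose that $j$ is long and that the points $p_i^j$ are at bounded
distance from each other. For a large subfamily we have
$\rho(c_i^j)=\exp(t_i\xi)$, where $\xi$ is a Killing field independent of
$i$, and $|t_i|\,|\xi|$ is the length of the leaves. Except possibly in
case \textup{(a)} with $k=1$, we may also assume that the ratios of the
$|t_i|$ are at most $2$.
\end{lemma}
\begin{proof}
Write $c_i=c_i^j$. Seen from $p_1^j$, the elements $\rho(c_i)$ are
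bounded and their absolute traces tend to $2$. The first assertion
follows from Lemma~\ref{lem:commute}.

If no large subfamily has ratios at most $2$, then there are four indices,
say $0,1,2,3$, with $t_1,t_2,t_3=o(t_0)$. We choose a simple loop $u$ along
$\alpha_0$. If $j>1$, take $u=c_0^{j-1}$ and $y=p_0^j$. If $j=1$, put
$y=q_0^1$. In that case take $u=c_0^2$ if $k>1$, and take for $u$ a loop of
the handle, based through $\alpha_0$, if $k=1$. The element $u$ moves the
point $\tilde y\in\widetilde S$ of the lifted arc over $y$ by at most
$4R_1$, and $u$ is not a power of $c_0$.

The images of $c_0$ and $uc_0u^{-1}$ have no common fixed point in $\cH$.
To see this, note that they move $y$ and $\rho(u)y$, respectively, by at
most $\delta$. Displacement does not increase along a ray towards a fixed
point. Two rays towards a common fixed point would come within $\delta$ of
each other, at a distance from $y$ bounded in terms of $R_1$ and $\delta$.
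The ball of radius $L_0-2$ about $\tilde y$ has no branch point, so it
develops isometrically. In this ball we would find a point moved at most
$3\delta$ by two noncommuting elements of $\Gamma$. This contradicts the
choice of $\delta$.

Seen from $y$, the elements $\rho(u)$ and $t_0\xi$ are bounded, so the
images of $c_1,c_2,c_3$ tend to the identity. Slide one of these three
loops along $u$. We obtain three successive loops whose images tend to the
identity. Two of the images lie in $\exp(\mathbb R\xi)$, and the third has
no fixed point in common with this subgroup. This contradicts
Proposition~\ref{prop:sphere}.
\end{proof}

\begin{lemma}\label{lem:sync}
After passing to a large subfamily and twisting the arcs in their tubes,
for each $j$ the points $p_i^j$ are at bounded distance from each other,
and so are the points $q_i^j$.
\end{lemma}
\begin{proof}
The points $p_i^1$ lie within $L$ of the developed base point, and
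$p_i^{j+1}$ lies within $R_1$ of $q_i^j$. So it is enough to pass from
$p_i^j$ to $q_i^j$. This is immediate unless $j$ is long. Let $j$ be long,
and take $t_i$ and $\xi$ from Lemma~\ref{lem:widths}. We claim that we can
arrange for the $|t_i|$ to have bounded ratios, and for the lengths $l_i$
of the leaves at the points $q_i^j$ to have bounded ratios.

Outside case (a) with $j=k$, we have $l_i=\delta$, and the claim follows
from Lemma~\ref{lem:widths}.

In case (a) with $j=k>1$, apply that lemma also to the first tubes of the
reversed arcs. It gives $l_i=|t_i'|\,|\xi'(z_i)|$, where the $|t_i'|$ have
bounded ratios and the $z_i$ lie within $L$ of the developed base point.
Each $z_i$ is at distance at least $1$ from any zero of $\xi'$, since the
surface is smooth near $\partial H$. So the $l_i$ have bounded ratios.

In case (a) with $k=1$, the closed loops $\alpha_i$ and the loops around
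the two ends of their tubes form simple bridges $(c_i,\alpha_i,c_i')$. We
may assume that $\rho(c_i)$ and $\rho(c_i')$ converge. Each limit is
parabolic or trivial. By Lemma~\ref{lem:simple}, neither is trivial. The
first limit shows that the ratios of the $|t_i|$ tend to $1$. The second
shows that $l_i$ is bounded below. This proves the claim.

By the claim, the norms $|\xi(q_i^j)|=l_i/|t_i|$ have bounded ratios. So
the points $q_i^j$ lie at bounded distance from one level set of $|\xi|$.
A level set consists of at most two orbits of $\exp(\mathbb R\xi)$, and we
keep a large subfamily near one of them. Twisting $\alpha_i$ in the tube
moves $q_i^j$ along its own orbit in steps of length $l_i\le\delta$.
Suitable powers of these twists bring all the $q_i^j$ within bounded
distance of one point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
Take the arcs given by Lemma~\ref{lem:sync}. In case (c), their terminal
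handles, based through the arcs, are successive. Seen from $q_1^k$, they
have bounded images. This contradicts Proposition~\ref{prop:bounded}.

In case (a), let $b_i$ be the closed loop $\alpha_i$, and let $x$ be the
developed base point. In case (b), let $b_i$ be the terminal cycle, based
through the initial part of $\alpha_i$, and let $x$ be the developed
starting point of the cycle of $\alpha_1$. The starting points of all the
cycles develop within bounded distance of $x$.

In either case, let $c_i$ go around the first tube of the cycle, reached
along $b_i$. Let $c_i'$ go around its last tube, reached along
$b_i^{-1}$. The triples $(c_i,b_i,c_i')$ are bridges, and the images of
$c_i$ and $c_i'$ move $x$ a bounded distance. By Lemma~\ref{lem:sync}, the
points $\rho(b_i)x$ are at bounded distance from each other. So the
elements $\rho(b_i^{-1}b_j)$ are also bounded, seen from $x$.
Lemma~\ref{lem:bridges} now gives a large family of successive handles
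with bounded images. This contradicts Proposition~\ref{prop:bounded}.
\end{proof}

\section{Orbit closures and invariant measures}\label{sec:end}

Fix $\varepsilon>0$. Let $g$ be large, let $0<|e|\le(2-\varepsilon)g$, and
let $[\rho]\in\mathcal X_e$. A decomposition $\sigma_0\#\dots\#\sigma_m$
is \emph{admissible} if each summand is a compressible torus or has
nonzero Euler number of the same sign as $e$. We number the summands so
that $e(\sigma_0)\ne0$.

\subsection{Splitting into many summands}

\begin{proposition}\label{prop:many}
There is $c>0$, depending only on $\varepsilon$, such that if $Z(\rho)$
satisfies \textup{(Z1)}, then $\rho$ has an admissible decomposition with
at least $cg$ summands.
\end{proposition}
\begin{proof}
Choose an admissible $\sigma=\sigma_0\#\dots\#\sigma_m$ in $Z(\rho)$ with
$m$ maximal. By Lemma~\ref{lem:replace} and maximality, $Z(\sigma_i)$ is
reduced whenever $e(\sigma_i)\ne0$. Let $h_i$ be the genus of $\sigma_i$,
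and put $B_i=2h_i-2-|e(\sigma_i)|$. Theorem~\ref{thm:reduced}, applied
with $\varepsilon/2$, gives $B_i\le\varepsilon h_i/2+2g_1$ for every $i$.
Hence
\[
 \varepsilon g-2\le B=2m+\sum_iB_i
 \le 2m+\frac{\varepsilon g}2+2g_1(m+1).
\]
So $m$ is at least a positive constant times $g$.

It remains to pass from $\sigma$ to $\rho$. For $j\ge1$, let $l_j$ be the
killed nonseparating loop if $\sigma_j$ is a compressible torus, and the
boundary loop of the summand otherwise. Choose representations
$\rho_n\to\sigma$ in the orbit of $\rho$. We claim that for large $n$ at
most two of the $l_j$ survive under $\rho_n$.

If not, after renumbering and passing to a subsequence we have
$\rho_n(l_j)=\exp(s_{j,n}\xi_{j,n})$ for $j=1,2,3$. Here
$0<s_{j,n}\to0$, and the $\xi_{j,n}$ converge to unit vectors $\xi_j$.
Pushing the curve $l_j$ along a loop $\lambda_j$ in the summand $\sigma_0$
gives another successive triple, in which $\xi_j$ is replaced by
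$\operatorname{Ad}\sigma(\lambda_j)\xi_j$. The adjoint action of the image
of $\sigma_0$ is irreducible, so we can make the three vectors linearly
independent. For large $n$, the three images then have no common fixed
point, and their product is nontrivial. This contradicts
Proposition~\ref{prop:sphere}, and proves the claim.

Absorb the at most two exceptional summands into the zeroth one. By
continuity of the Euler number, this gives an admissible decomposition of
$\rho_n$ with at least $m-1$ summands.
\end{proof}

\subsection{A redundant summand}

\begin{proposition}\label{prop:final}
If $\rho$ has dense image, then some element of $Z(\rho)$ has an
irrational simple curve.
\end{proposition}
\begin{proof}
Suppose not. By Proposition~\ref{prop:many} we have an admissible
decomposition $\rho=\rho_0\#\dots\#\rho_m$ with $m+1\ge cg$. Let
$\Lambda_j$ be the group generated by the images of
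$\rho_0,\dots,\rho_j$.

Suppose that $\Lambda_0\subset\dots\subset\Lambda_{m-1}$ is a strictly
increasing chain of lattices. The coarea of $\Lambda_0$ is at most
$4\pi g$, and every lattice in $G$ has coarea at least $\pi/21$. So
$2^{m-1}\le84g$, which is false for large $g$. Therefore $\Lambda_{m-1}$
is dense, or $\Lambda_{j-1}=\Lambda_j$ for some $j$. In either case there
is $j\ge1$ such that the summands other than $\rho_j$ generate a dense
subgroup.

If $\rho_j$ is a compressible torus, we can multiply the image of its
generator $b$ by any element of this subgroup. So $b$ has arbitrary image
in $Z(\rho)$. Otherwise we can conjugate $\rho_j$ by any $h\in G$ within
$Z(\rho)$. Both $\rho_0$ and $\rho_j$ have nonzero Euler number, so each
has a nonabelian handle. They therefore contain positive simple loops $u$
and $v$ with hyperbolic images. As $h$ varies, the trace of
$\rho(u)h\rho(v)h^{-1}$ takes every real value. In both cases we obtain an
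irrational simple curve, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:orbits} and~\ref{thm:measures}]
By Propositions~\ref{prop:final} and~\ref{prop:twist}, the set $U$ is
exactly the set of classes with dense image, and the orbit closure of each
of its points contains $U$.

A discrete representation with $|e|<2g-2$ is not faithful. Faithful
representations are dense in $\mathcal X_e$ \cite{DK}. So the complement
of $U$ lies in a countable union of proper analytic subsets, and $U$ is
dense and of full measure. This proves Theorem~\ref{thm:orbits}. By
Theorem~\ref{thm:mw}, it also shows that $\mu_e$ is ergodic.

Let $\nu$ be a nonzero ergodic invariant Radon measure. If it is
concentrated on $U$, then it is a multiple of $\mu_e$ by
Proposition~\ref{prop:twist}. Otherwise $\nu$-almost every class has
discrete image. By ergodicity, almost every orbit is dense in the support
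of $\nu$. Orbits of discrete representations are locally finite, so the
support is a single orbit, and $\nu$ is a multiple of its counting
measure. Conversely, the counting measure on a locally finite orbit is an
ergodic invariant Radon measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The holonomies of branched hyperbolic structures form a nonempty open
invariant subset of $\mathcal X_e$ \cite[Lemma~6.2]{Wan}. This set
contains every dense orbit. The other two assertions about
representations with dense image were proved above. If $\rho$ has discrete
image, then its orbit is closed, so $Z(\rho)$ satisfies (Z1).
Proposition~\ref{prop:many} shows that $\rho$ kills an essential simple
curve.
\end{proof}

\end{document}
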